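\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Superintegrable rational potentials]{Classification of superintegrable rational potentials in the complex Euclidean plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all rational potentials in the complex Euclidean plane whose equations of motion have three independent rational first integrals.
Neither a bound on the order of the integrals nor separation of variables is assumed.
The potentials form eight explicit families, two of which are governed by hidden linear equations with resonant frequencies.
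In every case the integrals can be chosen polynomial in the momenta.
\end{abstract}

\maketitle

\noindent\textbf{keywords}
Superintegrable system, rational first integral, algebraic trajectory, holonomy, Newton polygon.

\section{Introduction}

We consider the motion of a point in the complex Euclidean plane under a rational potential.
In the isotropic coordinates $z=x+iy$, $w=x-iy$ the energy is $H=\dot z\dot w+V(z,w)$. For real $z$ and $w$ the same expression describes the Minkowski plane.
The system is called superintegrable if it has three independent first integrals, and a basic problem of the subject is to find all such systems, see \cite{MPW}.

For integrals of order two in the momenta, this problem was solved in \cite{FMSUW} for the real plane and in \cite{KKPM} for the complex plane.
Cubic integrals are studied in \cite{Dr,GW}.
Integrals of arbitrarily high order occur for the caged oscillators \cite{EV}, for the potentials of Tremblay, Turbiner and Winternitz \cite{TTW}, and for complex analogues of them \cite{KKM}.
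The determining equations for an integral of a given order are derived in \cite{PW}. They are nonlinear and their number grows with the order.
The results for arbitrary order in \cite{EWY,MP} assume separation in polar or Cartesian coordinates.
For homogeneous potentials, differential Galois theory gives necessary conditions \cite{MPY}.
In dimension one, the related problem of finding the rational isochronous potentials is solved in \cite{CV}.

We solve the classification problem in the complex plane for rational potentials and rational integrals of any order (Theorem \ref{main}).
Potentials that are not rational, such as that of Kepler, are not considered.
Besides the families just mentioned and two families of degree at most one in $w$, the list contains the potentials
\[
\frac{w^2}{z^4}+a\,zw+b\,z^6+c\,z^3
\qquad\text{and}\qquad
\frac{w^3}{z^5}+b\,\frac{w}{z^3}+a\,zw+c\,z^4,
\]
subject to resonance conditions with infinitely many solutions. We have not found these two families in the literature.

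We do not use the determining equations.
The trajectories of a superintegrable system are algebraic curves, so their holonomy is finite.
We rescale the potential until it becomes a small perturbation of a solvable one, and compute periods along the unperturbed curves.
This combines the Poincar\'e--Melnikov method with Ziglin's use of complex loops \cite{Zi} and with the relation between period and energy \cite{Go}.
The main difficulty is caused by the isotropic lines $z=\mathrm{const}$ and $w=\mathrm{const}$, along which poles of any order can occur.

Section \ref{sec-periods} fixes the notation and collects the facts on periods that we need.
In Section \ref{sec-poles} we show that the poles of a superintegrable potential lie on lines, describe their possible configurations, and bound the Newton polygon.
Section \ref{sec-class} contains the classification. Subsection \ref{sub-mirror} treats potentials with a non-isotropic pole, Subsections \ref{sub-low} and \ref{sub-high} treat the remaining ones, and Subsection \ref{sub-list} gives the resulting list and some examples.

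\section{Superintegrable potentials and periods}\label{sec-periods}

For $V\in\C(z,w)$ the equations of motion are
\begin{equation}\label{motion}
\ddot z=-V_w,\qquad \ddot w=-V_z .
\end{equation}
They are Hamiltonian for $H=\dot z\dot w+V$ and $\omega=d\theta$, where $\theta=\dot w\,dz+\dot z\,dw$.
We denote by $D$, or by a dot, the corresponding derivation of $K=\C(z,w,\dot z,\dot w)$. Time is complex.
Throughout the paper $s=zw$, and $x,y$ are defined by $z=x+iy$, $w=x-iy$.

\begin{definition}
The potential $V$ is \textit{superintegrable} if the kernel of $D$ in $K$ has transcendence degree three.
It is \textit{polynomially superintegrable} if there are three algebraically independent first integrals in $\C(z,w)[\dot z,\dot w]$.
\end{definition}

The general trajectory of a superintegrable potential lies on an algebraic curve.
Allowing algebraic first integrals would not change the notion, since the coefficients of their minimal polynomials are again first integrals. Integrals with transcendental coefficients, such as logarithms, are not allowed.

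Two potentials are \textit{equivalent} if they are related by transformations
\[
V\mapsto c_1V(c_2z+z_0,\,c_3w+w_0)+c_4,\qquad c_1c_2c_3\neq0,
\]
and possibly by the exchange of $z$ and $w$. After rescaling time, equivalent potentials have isomorphic equations of motion.

A \textit{degeneration} of $V$ is a family
\[
V_\ep=\ep^{\delta}\,V(z_0+\ep^{\alpha}z,\,w_0+\ep^{\beta}w)=V_0+\ep V_1+\ep^2V_2+\cdots
\]
with $\alpha,\beta,\delta\in\Z$ and no pole along $\ep=0$. We call $V_0$ a \textit{limit} of $V$.
For instance, the part of a Laurent polynomial supported on a face of its Newton polygon is a limit.

A \textit{cycle} of $V_0$ is a closed path $\gamma$ on a general trajectory of $V_0$ in phase space, avoiding the singularities of the functions under consideration.
A family $W_\ep$ with $W_0=V_0$ \textit{closes along $\gamma$} if, for all small $\ep$, its holonomy along $\gamma$ is the identity of a transversal. Then $\gamma$ deforms to a closed path on every nearby trajectory of $W_\ep$.

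Part (1) of the next lemma is a form of Ziglin's lemma \cite{Zi}.

\begin{lemma}\label{limits}
Let $V\ne0$ be superintegrable.
\begin{enumerate}
\item Every limit of $V$ is superintegrable. The restriction of \eqref{motion} to the level $H=0$ has two independent rational first integrals.
\item Every degeneration $V_\ep$ closes along every cycle of $V_0$.
\item Along a closed path on a general trajectory of the level $H=0$, the holonomy in the whole phase space is the identity.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider either \eqref{motion} with the first integral $F=H$, or the system defined by $V_\ep$ in the variables $z,w,\dot z,\dot w,\ep$ with the first integral $F=\ep$.
In both cases the field of rational functions has transcendence degree one over the field of first integrals.
For the valuation of the divisor $F=0$, the extension of residue fields therefore has transcendence degree at most one.
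Residues of first integrals are first integrals on $F=0$, and (1) follows.

A holonomy germ $h$, taken on a transversal hyperplane, preserves the fibers of the generically finite rational map given by the first integrals. Hence $h$ has finite order.
In (2) and (3), $h$ is the identity on $F=0$ by (1), and it preserves $F$.
So its linear part is unipotent. A germ of finite order with unipotent linear part is the identity.
\end{proof}

\begin{lemma}\label{periods}
Let $V\neq0$ be superintegrable.
\begin{enumerate}
\item Let $V_\ep$ be a degeneration and let $W_\ep$ close along a cycle $\gamma$ of $V_0$. If $V_\ep-W_\ep=\ep^rR+O(\ep^{r+1})$ with $r\ge1$, then the integral $\oint R\,dt$ over the cycles of $V_0$ near $\gamma$ depends only on their energy.
\item If $V(\mu^\alpha z,\mu^\beta w)=\mu^{\delta}V(z,w)$ with $\delta\ne\alpha+\beta$, then $dt$ is the differential of a rational function on the general trajectory of the level $H=0$.
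\end{enumerate}
\end{lemma}
\begin{proof}
Take a family of closed paths on trajectories of $V_\ep$, with energy $E$, and put $S=\oint\theta$. Since $\omega(\,\cdot\,,D)=dH$, we have
\[
dS=\Big(\oint dt\Big)\,dE-\Big(\oint\partial_\ep V_\ep\,dt\Big)\,d\ep .
\]
If all nearby trajectories carry such paths, then $S$ and both integrals in this formula are functions of $(E,\ep)$ alone.

(1) By Lemma \ref{limits}, this applies to $V_\ep$ as well as to $W_\ep$.
Let $G(E,\ep)$ be the difference of the functions $\oint\partial_\ep V_\ep\,dt$ and $\oint\partial_\ep W_\ep\,dt$.
The closed paths of the two families through a point $p$ differ by $O(\ep^r)$, and so do their energies. If $E(p,\ep)$ is one of these energies, then
\[
G(E(p,\ep),\ep)=r\ep^{r-1}\oint R\,dt+O(\ep^r).
\]
The lowest order term in $\ep$ on the left is a function of $E(p,0)$.

(2) By Lemma \ref{limits}(3), a period $\oint dt$ is locally constant on the level $H=0$.
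The scaling preserves this level and multiplies time by $\mu^{(\alpha+\beta-\delta)/2}$. Hence all periods of $dt$ vanish, including its residues.
\end{proof}

The following lemma supplies the comparison families $W_\ep$.

\begin{lemma}\label{regular}
Let $W_0$ be a rational potential with derivation $D_0$. Let $\phi_1,\phi_2\in\C[z,w]$ be algebraically independent and annihilated by a power of $D_0$, and let
\[
W_\ep=W_0+\ep W_1+\dots+\ep^rW_r,\qquad W_1,\dots,W_r\in\C[\phi_1,\phi_2].
\]
Continue a solution along a closed path in the $t$-plane on which it is regular for $\ep=0$. Then, for small $\ep$, the functions $\phi_j,\dot\phi_j$ return to their initial values.
In particular, $W_\ep$ closes along every cycle of $W_0$.
\end{lemma}
\begin{proof}
The elements of $K$ annihilated by a power of $D_0$ form a Poisson algebra $\mathcal A$ containing $W_1,\dots,W_r$.
So the derivation $D_\ep$ of $W_\ep$ preserves $\mathcal A[\ep]$, and it acts as $D_0$ on each quotient $\ep^n\mathcal A[\ep]/\ep^{n+1}\mathcal A[\ep]$.
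Thus, for every $n$, some $D_\ep^k\phi_j$ is divisible by $\ep^n$.
It follows that along a solution all Taylor coefficients of $\phi_j$ with respect to $\ep$ are polynomials in $t$. This proves the first assertion.

On a general trajectory of $W_0$ some derivative of $\phi_1$ is a non-constant affine function of $t$, so cycles are closed in the $t$-plane.
The second assertion follows because $\phi_1,\phi_2,\dot\phi_1,\dot\phi_2$ are local coordinates at a general point.
\end{proof}

\begin{lemma}\label{linear}
\begin{enumerate}
\item If $V$ is superintegrable, then on every finite dimensional $D$-stable subspace of $K$ the map $D$ is either nilpotent, or diagonalizable with eigenvalues in $\kappa\Z$ for some $\kappa\in\C$.
\item If two algebraically independent $\phi_1,\phi_2\in\C[z,w]$ are annihilated by $\prod_{j=-n}^{n}(D-j\kappa)$ for some $n$ and some $\kappa\in\C$, then $V$ is polynomially superintegrable.
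\end{enumerate}
\end{lemma}
\begin{proof}
(1) On a general trajectory an eigenvector restricts to a non-zero multiple of $e^{\lambda t}$, and a Jordan block yields a quotient restricting to $t+\mathrm{const}$.
Any two of these functions must be algebraically dependent.

(2) The ring $\mathcal R$ generated by all $D^k\phi_j$ lies in $\C(z,w)[\dot z,\dot w]$ and has transcendence degree four. Let $\mathcal R_0$ be the kernel of $D$ in $\mathcal R$.
If $\kappa=0$, then $D$ is locally nilpotent, and $\mathcal R$ is algebraic over $\mathcal R_0[g]$ for any $g\in\mathcal R$ with $Dg\ne0=D^2g$.
If $\kappa\ne0$, then $\mathcal R$ is graded by the eigenvalues of $D$, and changing the sign of the velocities reverses the grading. So degrees of both signs occur, and $\mathcal R$ is algebraic over $\mathcal R_0[g]$ for any homogeneous $g\neq 0$ of non-zero degree.
\end{proof}

Finally we recall a classical fact. For $\mu,\nu\in\mathbb Q$,
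\begin{equation}\label{beta}
\begin{gathered}
\text{if } Z^{\mu-1}(1-Z)^{\nu-1}dZ \text{ has an algebraic primitive,}\\
\text{then } \mu,\ \nu \text{ or } 1-\mu-\nu \text{ is a positive integer.}
\end{gathered}
\end{equation}
Indeed, the integral over the Pochhammer contour must vanish, and it is a non-zero multiple of $1/\big(\Gamma(1-\mu)\Gamma(1-\nu)\Gamma(\mu+\nu)\big)$, see \cite[\S12.43]{WW}.

\section{Poles and Newton polygons}\label{sec-poles}

An irreducible curve is \textit{isotropic} if it is a line $z=\mathrm{const}$ or $w=\mathrm{const}$.
We begin with the residues produced by a pole of a perturbation.

\begin{lemma}\label{tangency}
Let $V_\ep$ be a degeneration of a superintegrable potential. Let $\Gamma=\{g=0\}$ be an irreducible curve which is a pole of $V_r$, $r\ge1$, but not of $V_0,\dots,V_{r-1}$.
Then the residue of $V_r\,dt$ at a point where a general trajectory of $V_0$ crosses $\Gamma$ depends locally only on the energy.
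Moreover, $\Gamma$ is a line and
\[
g_z\,\partial_wV_0+g_w\,\partial_zV_0=0\quad\text{on }\Gamma .
\]
\end{lemma}
\begin{proof}
Let $\gamma$ be a small circle around the crossing point. The family $\sum_{j<r}\ep^jV_j$ is holomorphic near the disc bounded by $\gamma$, so it closes along $\gamma$. Lemma \ref{periods}(1) gives the first assertion.

Write $V_r=\phi/g^k$, with $\phi$ regular and non-zero at the general point of $\Gamma$, and let $D$ and $H$ refer to $V_0$.
The residue is the following rational function on the threefold $g=0$:
\[
\frac{1}{(k-1)!}\Big(\frac1{\dot g}D\Big)^{k-1}\frac{\phi}{\dot g}
=c_k\,\frac{\phi\,\ddot g^{\,k-1}}{\dot g^{\,2k-1}}+O(\dot g^{\,2-2k}),\qquad c_k\neq0 .
\]
Suppose that $\ddot g$ does not vanish identically on the surface $\Sigma=\{g=\dot g=0\}$ of tangent vectors to $\Gamma$.
Then the residue has a pole along $\Sigma$. Since it is algebraically dependent on $H$, the function $H=\dot z\dot w+V_0$ is constant on $\Sigma$.
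So $\Gamma$ is isotropic, say $g=z-z_0$, and $V_0$ is constant on $\Gamma$. But then $\ddot g=-\partial_wV_0$ vanishes on $\Sigma$, a contradiction.

Hence $\ddot g=0$ on $\Sigma$. The part of this identity that is quadratic in the velocities says that $\Gamma$ is a line. The remaining part is the stated equation.
\end{proof}

\begin{lemma}\label{polar}
The poles of a superintegrable potential $V$ lie on lines.
If $\ell=0$ is one of them and $(\ell,v)$ are affine coordinates, then the polar part of $V$ along it is $\sum_{k\ge2}a_k(v)\ell^{-k}$, where $a_k$ is a polynomial of degree at most $k-2$.
Consequently, $V$ is the sum of its polar parts and a polynomial.
\end{lemma}
\begin{proof}
Apply Lemma \ref{tangency} to $V_\ep=\ep V$, so that $V_0=0$. The poles lie on lines.
The residue is a function of $\dot z\dot w$ and is homogeneous of degree $-1$ in the velocities, so it equals $c\,(\dot z\dot w)^{-1/2}$. As it is rational, $c=0$.
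Write the polar part as $\sum_{k\geq1}a_k(v)\ell^{-k}$. The vanishing of the residue on the line $v=v_0+m\ell$ means that
\[
\sum_{k\ge1}\frac{a_k^{(k-1)}(v_0)}{(k-1)!}\,m^{k-1}=0 .
\]
Hence $a_k^{(k-1)}=0$ for all $k\geq 1$.
\end{proof}

\begin{lemma}\label{monomials}
\begin{enumerate}
\item Along a non-isotropic irreducible curve, a zero of a non-zero superintegrable potential is simple and a pole is double.
\item If $z^aw^b$ is superintegrable, then $ab=0$, or $a=b=1$, or $a+b=-2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $k\neq0$ be the order along the curve. The degeneration with $\alpha=\beta=1$ and $\delta=-k$ at a general point of the curve has a limit equivalent to $y^k$.
For this potential $x$ is affine in $t$, so $dt=dy/\sqrt{e-y^k}$ has an algebraic primitive for general $e$.
Now \eqref{beta} with $\mu=1/k$ and $\nu=1/2$ gives $k=1$ or $k=-2$.

(2) Assume $(a,b)\ne(1,1)$. By Lemma \ref{polar}, $a,b\neq-1$ and at most one of them is negative.
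On the level $H=0$, equations \eqref{motion} give $\dot z=c_1w^b$ and $\dot w=c_2z^a$ with constants $c_1,c_2$.
After rescaling, a general trajectory of this level thus satisfies $z^{a+1}=Z$, $w^{b+1}=1-Z$, and $dt$ is a multiple of the form in \eqref{beta} with $\mu=1/(a+1)$, $\nu=1/(b+1)$.
By Lemma \ref{periods}(2) it has an algebraic primitive. Since $\mu+\nu>-1$, we get $\mu=1$, $\nu=1$ or $\mu+\nu=0$.
\end{proof}

Homogeneous potentials of degree $-2$ can be integrated directly. For positive integers $k$ and $N$ put
\begin{align*}
T_{k,b,c}&=s^{k-1}\Big(\frac{b}{(z^k-w^k)^2}+\frac{c}{(z^k+w^k)^2}\Big),\\
M_{N,b}&=\frac{w^{N-1}}{z^{N+1}}+b\,\frac{w^{N/2-1}}{z^{N/2+1}},
\end{align*}
where in the second formula $b=0$ if $N$ is odd. The superintegrability of these potentials is known, see \cite{TTW,KKM}. We include a proof because we need the solutions.

\begin{lemma}\label{minustwo}
Let $V=f(u)/s$, where $u=w/z$ and $f$ is rational.
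\begin{enumerate}
\item If $f$ has poles at both $0$ and $\infty$, then $V$ is not superintegrable.
\item Let $V=T_{k,b,c}$ and $\zeta=z^{2k}+w^{2k}$, or let $V=M_{N,b}$ and $\zeta=z^N$. Then $s$ and $\zeta$ are annihilated by a power of $D$, and $V+as$ is polynomially superintegrable for every $a\in\C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Homogeneity gives $\ddot s=2H$. So on a general solution $s=Ht_1t_2$, where $t_j=t-\tau_j$ with constants $\tau_1\ne\tau_2$.
The function $L=\dot s^2/4-sH$ is constant, and the definition of $H$ reads $(s\dot u/2u)^2=f(u)+L$. With $\tau=t_1/t_2$ this becomes
\begin{equation}\label{angle}
\frac{du}{u\sqrt{f(u)+L}}=\frac1{\sqrt L}\,\frac{d\tau}{\tau}.
\end{equation}

(1) Suppose that the trajectory is algebraic. Then $\tau$ is a rational function on it, because $\dot s$ is affine in $t$. So the right side of \eqref{angle} has poles, while for general $L$ the left side has none.

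(2) For $T_{k,b,c}$ put $v=u^k+u^{-k}$ and $n=2k$. Then $f=b/(v-2)+c/(v+2)$.
For $M_{N,b}$ put $v=u^{-N/2}$ and $n=N$. Then $f=v^{-2}+bv^{-1}$.
In both cases $\zeta=s^{n/2}v$, and by \eqref{angle}, $(\tau\,dv/d\tau)^2$ is $n^2/4$ times a monic quadratic polynomial in $v$.
Hence $v$ is a linear combination of $\tau^{n/2}$, $1$ and $\tau^{-n/2}$, so that
\begin{equation}\label{zeta}
\zeta=A\,t_1^{\,n}+B\,(t_1t_2)^{n/2}+C\,t_2^{\,n}.
\end{equation}
For $M_{N,0}$ we have $B=0$. The ratio $A/C$ is a free constant of integration.
Thus $s$ and $\zeta$ are polynomials in $t$ of degrees at most $2$ and $n$.

Let $a=\kappa^2\ne0$. The substitution $q(t)\mapsto\cos(\kappa t)\,q(\kappa^{-1}\tan\kappa t)$ of \cite{Ni}, where $q=(z,w)$, maps the solutions for $V$ to those for $V+as$. It turns $s$ and $\zeta$ into trigonometric polynomials of bounded degree.
So Lemma \ref{linear}(2) applies for all $a$.
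\end{proof}

A non-isotropic polar line is called a \textit{mirror}. By Lemmas \ref{polar} and \ref{monomials}, the polar part along a mirror $\ell=0$ is $c/\ell^2$ with constant $c$.

\begin{proposition}\label{config}
Let $V$ be superintegrable.
\begin{enumerate}
\item $V$ is invariant under the orthogonal reflection in each of its mirrors.
\item $V$ cannot have poles both along a line $z=z_0$ and along a line $w=w_0$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) We may assume that the mirror is $y=0$ and the polar part is $y^{-2}$.
Suppose that the part of $V$ which is odd in $y$ is non-zero, with lowest term $b(x)y^{2j+1}$, $j\geq 0$.
For general $x_0$ consider the degeneration given in the coordinates $x,y$ by
\[
V_\ep=\ep^2V(x_0+\ep x,\ep y)=W_\ep+\ep^{2j+3}\,b(x_0)\,y^{2j+1}+O(\ep^{2j+4}),
\]
where $W_\ep\in y^{-2}+\ep\,\C[\ep,x,y^2]$.
For $V_0=y^{-2}$, the coordinate $x$ is affine in $t$ and, after a translation of time, $y^2=et^2+1/e$ with $e=\dot y^2+y^{-2}$.
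By Lemma \ref{regular}, $W_\ep$ closes along the cycle given by a large circle in the $t$-plane. On this cycle
\[
\oint y^{2j+1}dt=2\pi i\binom{j+1/2}{j+1}e^{-j-3/2}.
\]
This is not a function of the energy $\dot x^2+e$, which contradicts Lemma \ref{periods}(1).

(2) Suppose that $z=0$ and $w=0$ are poles, and let $P$ be the lowest homogeneous part of $V$ at the origin. It is a limit of $V$.
By Lemma \ref{polar}, all monomials of the polar parts along the two axes have degree at most $-2$. Mirrors through the origin contribute terms of degree $-2$, and the rest of $V$ is regular at the origin.

If $P$ has degree $-2$, then it contains both polar parts along the axes. So $sP$ has poles at $u=0$ and $u=\infty$, which contradicts Lemma \ref{minustwo}(1).

Hence $P$ is a Laurent polynomial of degree $-k<-2$. By Lemma \ref{monomials}(2), each of its extreme monomials is $z^{-k}$ or $w^{-k}$. Say $z^{-k}$ is one of them.
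For suitable positive weights with $\alpha/\beta$ close to $1$, we obtain a degeneration of $V$ at the origin with $V_0=cz^{-k}$, $c\neq0$.
Since $V_\ep$ has a pole along $w=0$, so does some coefficient $V_r$. Lemma \ref{tangency} then requires $\partial_zV_0=0$ on $w=0$, which is false.
\end{proof}

\begin{proposition}\label{diagonal}
The Newton polygon of a superintegrable Laurent polynomial contains no point $(c,c)$ with $c>1$.
\end{proposition}
\begin{proof}
Suppose that it does, and take $c$ maximal. There is a supporting line at $(c,c)$ with an integral outer normal $(\alpha,\beta)$ such that $\alpha+\beta>0$.
Passing to the corresponding limit, we may assume that $V$ is quasi-homogeneous of weight $c(\alpha+\beta)$. Its polygon is then a point or a segment containing $(c,c)$.

We claim that $V$ has no critical point with $zw\ne0$.
By Euler's identity, $V$ would vanish at such a point, and so it would have a multiple zero along the orbit of the point under the scaling.
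If $\alpha\beta\ne0$, this contradicts Lemma \ref{monomials}(1).
If, say, $\alpha=0$, then $V=w^cA(z)$ would have a limit proportional to $z^kw^c$ with $k,c\ge2$, which contradicts Lemma \ref{monomials}(2).

The trajectories of the level $H=0$ are algebraic. Near a general one, their normalized closures form a holomorphic family of compact curves with parameters $b=(b_1,b_2)$.
By Lemma \ref{periods}(2), $t$ is a non-constant rational function on each curve, so it has a pole at some place.
As for autonomous equations of first order (compare \cite{CFS}), such a place gives a convergent Puiseux expansion of the solution at $t=\infty$, since a root of $1/t$ is a local parameter there.
After shrinking the set of parameters we have
\[
z=z_0(b)\,t^{d_1}+\cdots,\qquad w=w_0(b)\,t^{d_2}+\cdots,\qquad z_0w_0\ne0,
\]
with decreasing rational exponents and coefficients holomorphic in $b$.

On the level $H=0$ the form $\omega$ has rank two and its kernel is spanned by $D$. Therefore $\omega(\partial_{b_1},\partial_{b_2})$ is non-zero and independent of $t$.
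Its degree in $t$ is at most $d_1+d_2-1$, because $\omega=d\dot w\wedge dz+d\dot z\wedge dw$. Hence $d_1+d_2\ge1$.

Let $d$ be the maximum of $jd_1+kd_2$ over the monomials $z^jw^k$ of $V$, and let $P$ be the sum of the terms attaining it. Then $d\ge c(d_1+d_2)$.
On the other hand, $zV_z=-z\ddot w$ and $wV_w=-w\ddot z$ have degree at most $d_1+d_2-2<d$. So $(z_0,w_0)$ is a critical point of $P$.
This is impossible, since $P$ is either $V$ or a non-constant monomial.
\end{proof}

\section{Classification and Examples}\label{sec-class}

By Proposition \ref{config}(2), a superintegrable potential either has a mirror or, after exchanging $z$ and $w$ if necessary, belongs to $\C(z)[w]$. In the second case we argue according to its degree in $w$.

\subsection{Potentials with a mirror}\label{sub-mirror}

\begin{lemma}\label{cartesian}
Let $V=a_1x^2+a_2y^2+b_1x^{-2}+b_2y^{-2}+c_1x+c_2y$ with $b_1c_1=b_2c_2=0$.
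Then $V$ is superintegrable if and only if either $a_1=a_2=0$, or $a_1a_2\ne0$ and $\sqrt{a_1/a_2}\in\mathbb Q$. In these cases it is polynomially superintegrable.
\end{lemma}
\begin{proof}
Put $\phi_1=x$ if $b_1=0$, and $\phi_1=x^2$ otherwise. It is annihilated by $D(D^2+a_1)$ or by $D(D^2+4a_1)$, respectively, and not by $D$.
Define $\phi_2$ in the same way with $y$. Apply Lemma \ref{linear} to $\phi_1,\phi_2$ and the span of their derivatives.
\end{proof}

\begin{proposition}\label{mirrors}
A superintegrable potential with a mirror is equivalent to a potential as in Lemma \ref{cartesian} with $b_2\neq0$, or to $T_{k,b,c}+as$.
\end{proposition}
\begin{proof}
A reflection exchanges the two isotropic directions. So by Proposition \ref{config} all polar lines are mirrors, and $V=P+\sum c_\ell/\ell^2$ with a polynomial $P$ invariant under the reflections.
If $P$ has degree $d\ge1$, then its top homogeneous part is a limit of $V$. The Newton polygon of this part is symmetric about the diagonal, so it contains $(d/2,d/2)$. By Proposition \ref{diagonal}, $d\le2$.
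This settles the case of one mirror.

Let there be $n\geq2$ mirrors. No two are parallel, since reflecting them in each other would produce infinitely many.
The reflections permute the intersection points and fix their barycenter, so all mirrors pass through one point.
We may write them as $w=\xi z$ with $\xi$ in a finite set $\Xi$ containing $1$.
The reflection in $w=\xi z$ is $(z,w)\mapsto(w/\xi,\xi z)$. Hence $\Xi$ is stable under inversion and under multiplication by the squares of its elements.
It follows that $\Xi$ is the group of $n$-th roots of unity.

Write the polar parts as $c_\xi\,\xi/(w-\xi z)^2$. By invariance, $c_\xi$ depends only on the class of $\xi$ modulo squares. The identity
\[
\sum_{\xi^k=\pm1}\frac{\xi}{(w-\xi z)^2}=\pm\frac{k^2s^{k-1}}{(w^k\mp z^k)^2}
\]
shows that their sum is some $T_{k,b,c}$, with $k=n$ for odd $n$ and $k=n/2$ for even $n$.
For $n\ge3$, the invariant polynomials of degree at most two are spanned by $1$ and $s$.
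For $n=2$, the mirrors are $x=0$ and $y=0$, and these polynomials are spanned by $1,x^2,y^2$.
\end{proof}

\subsection{Potentials of degree at most one in $w$}\label{sub-low}

By Lemma \ref{polar}, a superintegrable potential of degree at most one in $w$ has the form
\[
V=w\,U'(z)+\Psi'(z),\qquad U,\Psi\in\C(z).
\]
If $U'=0$, then $H$, $\dot z$ and $\dot z^2w-Hz+\Psi$ are independent first integrals for every $\Psi$.
In the remaining case, our determination of $U$ is a variant of the argument of Chalykh and Veselov \cite{CV}.

\begin{proposition}\label{degreeone}
Up to equivalence, the superintegrable potentials $wU'+\Psi'$ with $U'\ne0$ are those in which
\[
U\in\{z,\ z^2,\ z^{-2},\ z^2+z^{-2}\}
\]
and $\Psi$ is a linear combination of the functions $U^j$ and $\ell^{1-2j}$, $j\ge0$. Here $\ell$ runs over the rational functions for which $\ell^2-U$ is constant.
All of them are polynomially superintegrable.
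\end{proposition}
\begin{proof}
The function $e=\dot z^2/2+U$ is a first integral, and
\begin{equation}\label{quadrature}
D(w/\dot z)=(H-\Psi')/\dot z^{2}.
\end{equation}
Call $G\in\C(z)$ \textit{admissible} if $dG/\dot z^3$ is exact on the curve $\dot z^2=2(e-U)$ for general $e$. Equivalently, all periods of $dG/\sqrt{e-U}$ are locally independent of $e$.
If $V$ is superintegrable, then \eqref{quadrature} shows that $z$ and $\Psi$ are admissible.

Conversely, let them be admissible. The two primitives can be written as $g_1/\dot z$ and $g_2/\dot z$ with $g_j\in\C(e,z)$.
They have at most simple poles where $\dot z=0$, and their other poles lie over fixed values of $z$. So $Q(e)g_j\in\C(z)[e]$ for some polynomial $Q\neq0$.
By \eqref{quadrature},
\[
Q(e)\,(w-Hg_1+g_2)/\dot z
\]
is a first integral independent of $e$ and $H$. It has no pole along $\dot z=0$, because this divisor is not invariant. Hence $V$ is polynomially superintegrable.

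Next we determine $U$. Lemma \ref{monomials}(2), applied to the limits of $wU'$, shows that the order of $U'$ at any finite point, and also its degree at infinity, belongs to $\{0,1,-3\}$.
If $U'$ has no finite zero, we obtain $U=z$ or $U=z^{-2}$ up to equivalence.

Otherwise $U$ has a non-degenerate critical point, and we may assume that the critical value is $0$. Write locally $U=\ell^2$ and $z=\sum c_n\ell^n$.
The period of $dz/\sqrt{e-\ell^2}$ around $\ell=\pm\sqrt e$ is constant only if $c_n=0$ for all odd $n\ge3$.
Then $z(-\ell)=z-2c_1\ell$, that is,
\[
U\big(z-2c_1\sqrt{U(z)}\big)=U(z).
\]
If $U$ were not a square in $\C(z)$, this identity would hold for both signs of the root. A general fiber $U=e$ would then be invariant under translation by $2c_1\sqrt e$, which is impossible.
So $\ell$ is rational, and $\sigma=z-2c_1\ell$ is a rational involution. After an affine change of $z$ we have $\sigma=-z$ or $\sigma=1/z$.
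Since $\ell$ is proportional to $z-\sigma$, we obtain $U=z^2$ or $U=z^2+z^{-2}$, up to equivalence and an additive constant.

It remains to find the admissible functions for these four $U$. In each case $\C(z)$ is a Galois extension of $\C(U)$ generated by square roots, and the space of admissible functions is stable under the Galois group.
So it suffices to consider eigenfunctions $G$. For these $dG=\phi(U)\,dU/\sqrt{R(U)}$, where $\phi$ is rational and $R$ is $1$, or $U-c=\ell^2$, or (in the last case only) $U^2-4$.

Take a loop in the $U$-plane along which $\sqrt R$ is single-valued, and expand the period of $dG/\sqrt{e-U}$ at $e=\infty$. The period is constant only if
\[
\oint U^n\phi(U)\,\frac{dU}{\sqrt R}=0\qquad\text{for all }n\ge0 .
\]
Small loops show that the finite poles of $\phi$ are roots of $R$.

If $R=1$, then $G$ is a polynomial in $U$, and every such polynomial is admissible.
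If $R=U^2-4$, a loop around both roots shows that $\phi/\sqrt R$ is a polynomial, so $\phi=0$.
If $R=\ell^2$, then $dG=\sum_{n\in\Z} a_n\ell^{2n}d\ell$ is a finite sum, and $dG/\sqrt{e-c-\ell^2}$ is a form on a conic. It has no residue over $\ell=0$, and its residues at infinity are constant exactly when $a_n=0$ for all $n\ge1$.

This gives the stated space of functions $\Psi$. In all four cases it contains $z$.
\end{proof}

\subsection{Potentials of higher degree in $w$}\label{sub-high}

Let $V=A(z)w^m+\cdots\in\C(z)[w]$ be superintegrable, with $A\neq0$ and $m\ge2$. We use the degeneration
\begin{equation}\label{winfty}
V_\ep=\ep^mV(z,w/\ep)=V_0+\ep V_1+\dots+\ep^mV_m,
\end{equation}
in which $V_r$ is the part of $V$ of degree $m-r$ in $w$.
By Lemma \ref{monomials}(2), the order of $A$ at each finite point and its degree at infinity belong to $\{0,-m-2\}$. So, up to equivalence,
\[
V_0=w^m\qquad\text{or}\qquad V_0=M_{N,0}=w^{N-1}z^{-N-1},\quad N=m+1\ge3 .
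\]

\begin{lemma}\label{polynomial}
If $V_0=w^m$, then $V$ is a polynomial. It has degree at most one in $z$, or it is equivalent to $k^2x^2+l^2y^2$ with positive integers $k,l$.
\end{lemma}
\begin{proof}
By Lemma \ref{tangency}, no $V_r$ has a pole along a line $z=z_0$.
Suppose that $n=\deg_zV\ge2$. Lemma \ref{monomials}(2), applied to the lexicographically leading term, shows that $V$ contains the monomial $z^n$.
If $V$ had a monomial of total degree at least three, the segment joining its exponent to $(n,0)$ or to $(0,m)$ would contradict Proposition \ref{diagonal}.
So $V$ is quadratic and contains $z^2$ and $w^2$. After rescaling, its quadratic part is $a_1x^2+a_2y^2\neq0$, and Lemma \ref{cartesian} applies.
\end{proof}

From now on $V_0=M_{N,0}$ with $N\geq3$, and $\zeta=z^N$.

\begin{lemma}\label{fermat}
Let $a\in\Z$ and $0\le j\le N-2$. If $\oint z^aw^j\,dt=0$ for all cycles of $V_0$, then $z^aw^j\in\C[s,\zeta]$ or $(a,j)=(-N-1,N-2)$.
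\end{lemma}
\begin{proof}
By \eqref{zeta}, a general trajectory satisfies $s=Ht_1t_2$ and $z^N=At_1^N+Ct_2^N$.
Put $\sigma=\sigma_0t_1/t_2$, where $\sigma_0^N=A/C$ is a free constant.
Up to constant factors, $t_2$, $t_1$ and $dt$ are $(\sigma-\sigma_0)^{-1}$, $\sigma(\sigma-\sigma_0)^{-1}$ and $(\sigma-\sigma_0)^{-2}d\sigma$. So $z^aw^jdt$ is a multiple of
\[
g(\sigma)\,(\sigma-\sigma_0)^{n}\,d\sigma,\qquad g=\sigma^j(1+\sigma^N)^{(a-j)/N},\quad n=-(a+j+2).
\]
By hypothesis this form has an algebraic primitive for general $\sigma_0$.

If $n<0$, the residue at $\sigma_0$ vanishes, so $g^{(-n-1)}=0$ and $g$ is a polynomial. Hence $(a-j)/N$ is a non-negative integer and $z^aw^j=s^j\zeta^{(a-j)/N}$.

If $n\ge0$, then $\sigma^kg\,d\sigma$ has an algebraic primitive for $0\le k\le n$. With $Z=-\sigma^N$, this is a multiple of the form in \eqref{beta} with
\[
\mu=\frac{j+1+k}{N},\qquad \nu=1-\frac{n+2j+2}{N}<1,\qquad 1-\mu-\nu=\frac{j+1+n-k}{N}.
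\]
So for each such $k$, $N$ divides $j+1+k$ or $j+1+n-k$.
For $k=0$ this gives $N\mid j+1+n$, and in particular $n\ge1$. For $k=1$ it then gives $j=N-2$.
For $k=2$ neither divisibility can hold, because $N\ge3$. Hence $n=1$ and $a=-N-1$.
\end{proof}

\begin{proposition}\label{shape}
If $V_0=M_{N,0}$ with $N\geq 3$, then $V$ is equivalent to
\begin{align*}
&M_{3,0}+as+b\zeta^2+c\zeta &&\text{if }N=3,\\
&M_{4,b}+as+c\zeta &&\text{if }N=4,\\
&M_{N,b}+as &&\text{if }N\ge5 .
\end{align*}
\end{proposition}
\begin{proof}
By Lemma \ref{tangency}, $V$ has no pole along $z=z_0\ne0$. So it is a Laurent polynomial.
A translation of $w$ removes the monomial $z^{-N-1}w^{N-2}$.
Put $B=w^{N/2-1}z^{-N/2-1}$ for even $N$, and $B=0$ for odd $N$.
We prove by induction on $r\geq 1$ that the terms of \eqref{winfty} satisfy
\[
V_r\in\C[s,\zeta]+\C B .
\]

By the induction hypothesis, $W_\ep=\sum_{k<r}\ep^kV_k$ is the sum of $M_{N,b'}$, with $b'=b\,\ep^{N/2}$ for some $b$, and an element of $\ep\,\C[\ep,s,\zeta]$.
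By Lemma \ref{minustwo}(2), Lemma \ref{regular} applies to $M_{N,b'}$ with $\phi_1=s$, $\phi_2=\zeta$ for every fixed $b'$.
Solutions depend holomorphically on $(b',\ep)$, so we may substitute $b'=b\,\ep^{N/2}$. Thus $W_\ep$ closes along every cycle of $V_0$.
By Lemma \ref{periods}(1), $\oint V_r\,dt$ depends locally only on the energy.

The scaling $(z,w,t)\mapsto(\mu^{N-1}z,\mu^{N+1}w,\mu^Nt)$ maps trajectories of $V_0$ to trajectories with the same energy.
The monomials of $V_r$ have the form $z^aw^j$ with $j=m-r\le N-2$, and the scaling multiplies $\oint z^aw^jdt$ by $\mu$ raised to the power
\[
(N-1)(a+j+1)+2j+1 .
\]
These exponents are distinct for distinct $a$. So every monomial of $V_r$ has exponent zero or has vanishing periods.
Since $0<2j+1<2(N-1)$, the exponent is zero only for the monomial $B$.
The other monomials lie in $\C[s,\zeta]$ by Lemma \ref{fermat}. This completes the induction.

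We now have $V=M_{N,b}+Q(s,\zeta)$ with a polynomial $Q$.
Give $z$ and $w$ the weights $N-2$ and $N+2$. Then $V_0$ and $s$ have weight $2N$, and $\zeta$ has weight $N(N-2)$.
The exponent of $V_0$ lies above the diagonal, and those of $Q$ lie on or below it.
If a monomial of $Q$ had weight greater than $2N$, the segment joining its exponent to that of $V_0$ would meet the diagonal beyond $(1,1)$. Proposition \ref{diagonal} excludes this.
So $Q$ is a linear combination of $s$ and of the powers $\zeta^k$ with $k(N-2)\le2$.
\end{proof}

For $N=3$ and $N=4$ the equations of motion become linear in suitable variables.

\begin{proposition}\label{three}
The potential $V=w^2z^{-4}+a\,zw+bz^6+cz^3$ is superintegrable if and only if the roots of
\[
\lambda^4+10a\lambda^2+9a^2-36b
\]
are all zero, or are distinct and have rational ratios. In these cases it is polynomially superintegrable.
\end{proposition}
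\begin{proof}
Put $\zeta=z^3$, $\eta=z\dot z^2-wz^{-2}$ and $\xi=\dot z^3-2w\dot z\,z^{-3}-\dot w\,z^{-2}$. Differentiating with \eqref{motion} gives
\begin{equation}\label{sys3}
\ddot\zeta=6\eta-3a\zeta,\qquad \dot\eta=\xi-\tfrac23a\dot\zeta,\qquad \dot\xi=-3a\eta+6b\zeta+3c .
\end{equation}
Therefore
\[
(D^4+10aD^2+9a^2-36b)\,\zeta=18c .
\]
The function $D^k\zeta$ has degree $k$ in the velocities for $k\le3$, so $1,\zeta,D\zeta,D^2\zeta,D^3\zeta$ are linearly independent.
On their span modulo constants, the minimal polynomial of $D$ is the given quartic. Lemma \ref{linear}(1) shows that the condition is necessary.

Conversely, distinct roots of this even quartic are non-zero. Since $s=\dot\zeta^2/9-\zeta\eta$, Lemma \ref{linear}(2) applies to $\zeta$ and $s$ in both cases.
\end{proof}

\begin{proposition}\label{four}
Let $c\ne0$. The potential $V=w^3z^{-5}+b\,wz^{-3}+a\,zw+cz^4$ is superintegrable if and only if the roots of
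\[
\lambda^3+4a\lambda+8c
\]
are distinct and have rational ratios. In this case it is polynomially superintegrable.
\end{proposition}
\begin{proof}
Put $\zeta=z^4$ and
\[
\eta=z^2\dot z^2-\frac{w^2}{z^{2}}-b,\qquad
\xi=\frac{\eta\dot\zeta-4s\dot s}{4\zeta},\qquad
\chi=\frac{\eta^2-\dot s^2}{\zeta}.
\]
Differentiating with \eqref{motion} gives
\begin{gather*}
\ddot\zeta=12\eta+8b-4a\zeta,\qquad
\dot\eta=2\xi-\tfrac12a\dot\zeta,\qquad
\dot\xi=\chi-3a\eta-2ab+4cs,\\
\dot\chi=-4a\xi+8c\dot s,\qquad
\ddot s=2H-4as-6c\zeta .
\end{gather*}
Eliminating $\eta,\xi,\chi$ and $H$, we obtain
\begin{equation}\label{sys4}
(D^2+4a)(D^2+16a)\,\dot\zeta=288c\,\dot s,\qquad (D^2+4a)\,\dot s=-6c\,\dot\zeta .
\end{equation}
Hence $\dot\zeta$ and $\dot s$ are annihilated by $\Pi(D)$, where
\[
\Pi(\lambda)=(\lambda^2+4a)^2(\lambda^2+16a)+1728c^2=\prod_{j\ne k}(\lambda-\lambda_j+\lambda_k)
\]
and $\lambda_1,\lambda_2,\lambda_3$ are the roots of the cubic.

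The six functions $D\zeta,\dots,D^4\zeta,Ds,D^2s$ are linearly independent. Indeed, their parts of highest degree in the velocities are non-zero multiples of $z^3\dot z$, $z^2\dot z^2$, $z\dot z^3$, $\dot z^4$, $z\dot w+w\dot z$ and $\dot z\dot w$.
By \eqref{sys4} and $c\ne0$, they lie in the span of the derivatives of $\dot\zeta$. So $\Pi$ is the minimal polynomial of $D$ on this span, and $\Pi\ne\lambda^6$.
If $V$ is superintegrable, Lemma \ref{linear}(1) shows that the six differences $\lambda_j-\lambda_k$ are distinct and lie in some $\kappa\Z$. Since the $\lambda_j$ are non-zero and have sum zero, they are distinct and have rational ratios.

Conversely, assume this condition. No $\lambda_j$ is the mean of the other two, because it would then be zero. So $\lambda\,\Pi(\lambda)$ has seven distinct roots in some $\kappa\Z$, and Lemma \ref{linear}(2) applies to $\zeta$ and $s$.
\end{proof}

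\subsection{The list}\label{sub-list}

\begin{theorem}\label{main}
For $V\in\C(z,w)$ the following statements are equivalent.
\begin{enumerate}
\item[(a)] $V$ is superintegrable.
\item[(b)] $V$ is polynomially superintegrable.
\item[(c)] $V$ is equivalent to one of the potentials below, where $a,b,c\in\C$ and $k,l$ are positive integers.
\end{enumerate}
\begin{enumerate}
\item[(F1)] $a(k^2x^2+l^2y^2)+b\,x^{-2}+c\,y^{-2}$.
\item[(F2)] $a\,x+b\,y^{-2}$.
\item[(F3)] $a\,zw+(zw)^{k-1}\big(b\,(z^k-w^k)^{-2}+c\,(z^k+w^k)^{-2}\big)$.
\item[(F4)] $\Psi'(z)$ with $\Psi\in\C(z)$.
\item[(F5)] $wU'(z)+\Psi'(z)$, where $\Psi$ is a finite linear combination of the following functions, with $j\ge0$:
\[
\begin{array}{ll}
U=z: & z^j,\\
U=z^2: & z^{2j},\ z^{1-2j},\\
U=z^{-2}: & z^{-2j},\ z^{2j-1},\\
U=z^2+z^{-2}: & U^j,\ (z+z^{-1})^{1-2j},\ (z-z^{-1})^{1-2j}.
\end{array}
\]
\item[(F6)] $w^{N-1}z^{-N-1}+b\,w^{N/2-1}z^{-N/2-1}+a\,zw$, where $N\ge3$ is an integer and $b=0$ if $N$ is odd.
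\item[(F7)] $w^2z^{-4}+a\,zw+b\,z^6+c\,z^3$, where $a=b=0$ or the roots of $\lambda^4+10a\lambda^2+9a^2-36b$ are distinct and have rational ratios.
\item[(F8)] $w^3z^{-5}+b\,wz^{-3}+a\,zw+c\,z^4$, where $c\neq0$ and the roots of $\lambda^3+4a\lambda+8c$ are distinct and have rational ratios.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume (a). If $V$ has a mirror, Proposition \ref{mirrors} and Lemma \ref{cartesian} give (F1), (F2) or (F3).
Otherwise we may assume $V\in\C(z)[w]$.
If $\deg_wV\le1$, Subsection \ref{sub-low} gives (F4) or (F5).
If $\deg_wV\ge2$ and the leading coefficient is constant, Lemma \ref{polynomial} gives (F1), or reduces to the previous case by exchanging $z$ and $w$.
If the leading coefficient is not constant, Propositions \ref{shape}, \ref{three} and \ref{four} give (F6), (F7) or (F8). This proves (c).

That (c) implies (b) was shown in Lemma \ref{cartesian} for (F1) and (F2), in Lemma \ref{minustwo} for (F3) and (F6), in Subsection \ref{sub-low} for (F4) and (F5), and in Propositions \ref{three} and \ref{four} for (F7) and (F8).
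Clearly (b) implies (a).
\end{proof}

The families overlap for special values of the parameters. We end with one example from each of (F5), (F7) and (F8).

\begin{example}
For $U=z^2+z^{-2}$ and $\Psi=(z-z^{-1})^{-1}$ we obtain
\[
V=2w\Big(z-\frac1{z^3}\Big)-\frac{z^2+1}{(z^2-1)^2}.
\]
This potential has three parallel polar lines. The lines $z=\pm1$ lie over zeros of $U'$, as Lemma \ref{tangency} requires.
\end{example}

\begin{example}
Let $V=w^2z^{-4}+cz^3$ with $c\ne0$. By \eqref{sys3}, $z^3$ is a polynomial of degree four in $t$. With the notation of Proposition \ref{three}, three independent first integrals are
\[
H=\eta^2-\tfrac13\dot\zeta\,\xi+c\,\zeta,\qquad \xi^2-6c\,\eta,\qquad \xi^3-9c\,\xi\eta+\tfrac92c^2\dot\zeta .
\]
Their orders in the momenta are $2$, $6$ and $9$.
\end{example}

\begin{example}
Let $V=w^3z^{-5}+b\,wz^{-3}-7zw+6z^4$. The cubic in (F8) is
\[
\lambda^3-28\lambda+48=(\lambda-2)(\lambda-4)(\lambda+6).
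\]
Hence, for every $b$, the functions $z^4$ and $zw$ are linear combinations of $1$, $e^{\pm2t}$, $e^{\pm8t}$ and $e^{\pm10t}$ along each solution. In particular, all trajectories lie on algebraic curves.
\end{example}

\end{document}
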